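\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\usepackage[round]{natbib}
\usepackage[colorlinks,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\Dc}{\mathcal{D}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\that}{\hat\theta}
\newcommand{\ttil}{\tilde\theta}
\newcommand{\lmin}{\lambda_{\min}}

\begin{document}

\title{Stability, consistency and a logarithm law for the\\
unmodified least-squares self-tuning regulator}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The self-tuning regulator combines recursive least squares with
certainty-equivalent minimum-variance control. Its control law divides by an
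estimated gain, and existing guarantees assume that the gain is known, modify
the algorithm, or exclude a null set of plants. We prove that none of this is
necessary. For every scalar minimum-phase ARX plant, every bounded reference,
and martingale noise with a moment of order above two, the unmodified regulator
is almost surely stable and optimal, provided it never divides by exactly zero.
The proviso is automatic for continuous noise and a nonzero initial gain
estimate. Moreover, all parameter estimates are strongly consistent without
external excitation, and the regret obeys an exact logarithm law. The proof
stitches mixture supermartingales into a confidence sequence of squared radius
$o(\log t)$, and shows that the feedback loop generates information of order at
least $\log t$ in every direction.
\end{abstract}

\section{Introduction}\label{sec:intro}

A natural way to control a noisy linear plant with unknown coefficients is to
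estimate them by least squares and, at each step, apply the input that would be
optimal if the estimates were correct. This is the self-tuning regulator of
\citet{AW73}, the standard first example of adaptive control. Its control law
divides by the leading input coefficient, called the \emph{gain}. When the gain
is estimated along with everything else, nothing in the recursion visibly keeps
the divisor away from zero. The convergence theorems that cover every plant
therefore take the gain as known, or alter the algorithm. They leave open
whether the plain algorithm converges.

This paper proves that it does. For orders $p,q\ge1$, the plant has inputs
$u_t$, outputs $y_t$ and noise $w_t$, related by
\begin{equation}\label{eq:plant}
y_{t+1}=\theta^\top\phi_t+w_{t+1},\qquad
\phi_t=(y_t,\dots,y_{t-p+1},u_t,\dots,u_{t-q+1})^\top,\qquad t\ge0,
\end{equation}
where $\theta=(a_1,\dots,a_p,b_1,\dots,b_q)^\top$ is unknown. Given a reference
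$(y^*_t)$, the regulator updates
\begin{equation}\label{eq:rls}
V_{t+1}=V_t+\phi_t\phi_t^\top,\qquad
\that_{t+1}=\that_t+V_{t+1}^{-1}\phi_t\,(y_{t+1}-\that_t^\top\phi_t),
\end{equation}
and chooses $u_t$ to solve
\begin{equation}\label{eq:control}
\that_t^\top\phi_t=y^*_{t+1}.
\end{equation}
The avoidable tracking error is $e_t=y_{t+1}-y^*_{t+1}-w_{t+1}$, and the
\emph{regret} is $R_T=\sum_{t<T}e_t^2$. A controller that knows $\theta$ has
zero regret. For example, if the plant is minimum phase and coprime and the
noise has variance $\sigma^2$, our main result (Theorem~\ref{th:main}) gives,
almost surely,
\begin{equation}\label{eq:example}
\that_T\to\theta\qquad\text{and}\qquad
R_T\sim\sigma^2\Big[(p+q-1)\log T+\log\Big(1+\sum_{t=1}^T y_t^{*2}\Big)\Big].
\end{equation}

The general result has four features.
\begin{enumerate}
\item[(P1)] \textbf{No safeguards}: there is no projection, probing signal or
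  floor on the gain estimate. The initial gain estimate may have the wrong sign.
\item[(P2)] \textbf{Every minimum-phase plant}: there is no exceptional set and
  no coprimeness condition, and the orders may be overestimated. The noise need
  not be Gaussian, bounded or independent.
\item[(P3)] \textbf{Strong consistency}: $\that_T\to\theta$ for every bounded
  reference, including $y^*\equiv0$.
\item[(P4)] \textbf{Exact regret}: $R_T$ is asymptotic to an explicit
  deterministic sequence of order $\log T$.
\end{enumerate}

The key tool is the construction of confidence sequences by mixing and stitching
exponential supermartingales, as developed by \citet{HRMS21}. One normal mixture
confines $\that_t$ to an ellipsoid of squared radius $O(\log t)$. When
$y^*\equiv0$, the information available about the gain is also only of order
$\log t$. The resulting interval for $b_1$ never shrinks and need not exclude
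zero. Stitching many mixtures, each tuned to one epoch, lowers the squared
radius to $o(\log t)$. Together with a lower bound on the information, this
makes the interval collapse onto $b_1$.

\subsection{Related work}

\citet{AW73} fixed the leading coefficient in advance and identified the
limiting controller on the assumption that the estimates converge.
\citet{GRC81} proved stability and optimality with a stochastic gradient
estimator in place of least squares. \citet{LW87} attained logarithmic regret
with a scheme that uses probing inputs.

The closest work is that of \citet{GC91} and \citet{Guo95}; see \citet{Guo20}
for a survey. They proved stability and optimality of the least-squares
regulator with known gain. For unknown gain they proved it after a small
modification that keeps the divisor above a slowly vanishing level.
\citet{Guo95} also obtained the law $R_T\sim(p+q-1)\sigma^2\log T$ for
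regulation of a coprime plant with known gain. We remove the modification, and
we obtain a logarithm law for unknown gain, arbitrary bounded references and
plants that need not be coprime.

A second line of work treats $\theta$ as random. For independent Gaussian noise,
\citet{Kumar90} established convergence of least-squares control schemes for all
$\theta$ outside a Lebesgue-null set. That method says nothing about a given
plant, and in general stochastic regression the exceptional set can be nonempty
\citep{NR94}. We know of no earlier proof of stability of
\eqref{eq:rls}--\eqref{eq:control} for every minimum-phase plant. This
comparison is with the published literature; we have not been able to survey
recent preprints on the problem.

Normal mixtures for vector martingales are due to \citet{PKL09}; see also
\citet{APS11}. \citet{WWR23} obtained stitched vector bounds that depend on the
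logarithm of the condition number of $V_t$. Here that logarithm can be of order
$\log t$, so we measure conditioning against a moving deterministic matrix
instead. The phenomenon that an adaptive design can learn a slope from its own
fluctuations was found in stochastic approximation by \citet{LR81}.

\subsection{Outline}

Section~\ref{sec:prelim} states the assumptions. Section~\ref{sec:estimates}
presents three estimates.
\begin{enumerate}
\item \emph{Stitching} gives a confidence ellipsoid whose radius is small unless
  the regret is large (Theorem~\ref{th:stitch}).
\item \emph{A determinant count} shows that the regret is at most polynomial in
  $\log T$ and the information about the gain (Theorem~\ref{th:apriori}).
\item \emph{Self-excitation} gives a lower bound on the information in every
  direction (Theorem~\ref{th:excite}).
\end{enumerate}
Section~\ref{sec:main} combines them, and Section~\ref{sec:ident} discusses
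identification. The three estimates are proved in Appendix~\ref{app:main}, and
the remaining statements in Appendix~\ref{app:other}.

\section{Preliminaries: the closed loop}\label{sec:prelim}

Let $d=p+q$, let $z$ be the backward shift, and put
$A(z)=\sum_{i=1}^pa_iz^{i-1}$ and $B(z)=\sum_{i=1}^qb_iz^{i-1}$. The initial
values of the plant, $\that_0$ and $V_0\succ0$ are deterministic. We write
$\E_t$ for expectation given $\Fc_t$, where $(\Fc_t)$ is a filtration. We assume
the following.
\begin{enumerate}
\item[(A1)] $B$ has no zero in $|z|\le1$. In particular $b_1\ne0$.
\item[(A2)] $(w_t)_{t\ge1}$ is adapted, with $\E_{t-1}w_t=0$,
  $\E_{t-1}w_t^2=\sigma^2>0$ and $\E_{t-1}|w_t|^\beta\le m$ for constants
  $\beta>2$ and $m<\infty$.
\item[(A3)] $(y^*_t)$ is deterministic and bounded.
\end{enumerate}
Let $\hat b_t$ be the estimate of $b_1$, and let
$\Ec=\{\hat b_t\ne0\text{ for all }t\}$ be the event that \eqref{eq:control}
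always determines $u_t$. To define the process off $\Ec$, set $u_t=0$ when
$\hat b_t=0$. By \eqref{eq:rls}, $\hat b_{t+1}$ is either equal to $\hat b_t$ or
a nonconstant affine function of $w_{t+1}$, with $\Fc_t$-measurable
coefficients. Hence $\Prob(\Ec)=1$ if $\hat b_0\ne0$ and the conditional laws of
the noise have no atoms \citep[cf.][]{MC85}.

Fix $\nu\in(2/\beta,1)$. The letters $c,C$ denote positive finite quantities
that may depend on the sample path but not on time, and may change from line to
line. We use two consequences of the martingale convergence theorem of
\citet{Chow65}. For any adapted $(f_t)$, almost surely,
\begin{align}
\sum_{t<T}f_tw_{t+1}&=o\Big(\sum_{t<T}f_t^2\Big)+O(1),\label{eq:chow1}\\
\sum_{t<T}f_tw_{t+1}^2&=(\sigma^2+o(1))\sum_{t<T}f_t+O(1)
\quad\text{if }0\le f_t\le1.\label{eq:chow2}
\end{align}
Also $w_t^2\le Ct^\nu$, by the Borel--Cantelli lemma.

Put $x_t=\theta^\top\phi_t=y^*_{t+1}+e_t$. Then $y_t=x_{t-1}+w_t$ for $t\ge1$
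and $B(z)u_t=x_t-A(z)y_t$ for $t\ge0$. By (A1), there are deterministic,
geometrically decaying vectors $H_j,K_j,\iota_j$ with
\begin{equation}\label{eq:rep}
\phi_t=\sum_{j=0}^{t-1}H_jw_{t-j}+\sum_{j=0}^tK_jx_{t-j}+\iota_t
=\phi^w_t+\phi^*_t+\sum_{j=0}^tK_je_{t-j}.
\end{equation}
Here $\phi^w_t$ is the first sum, and
$\phi^*_t=\iota_t+\sum_{j\le t}K_jy^*_{t+1-j}$ is deterministic and bounded.
Thus $\phi^w_t+\phi^*_t$ is the regressor under the controller that knows
$\theta$. The vector $H_0$ has entry $1$ at $y_t$ and $-a_1/b_1$ at $u_t$, the
vector $K_0$ has entry $1/b_1$ at $u_t$, and their other entries vanish. So
$H_0^\top\theta=0$ and $K_0^\top\theta=1$. Define the \emph{ideal design}
\begin{equation}\label{eq:G}
G_T=I+T\Gamma+\sum_{t<T}\phi^*_t\phi_t^{*\top},\qquad
\Gamma=\sigma^2\sum_{j\ge0}H_jH_j^\top.
\end{equation}

We write $\|v\|_M^2=v^\top Mv$, $P_t=V_t^{-1}$, $\ttil_t=\theta-\that_t$, and
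\begin{gather*}
\rho_t=\|\ttil_t\|_{V_t}^2,\qquad \ell_t=\|\phi_t\|_{P_t}^2,\qquad
\alpha_t=\frac{(\ttil_t^\top\phi_t)^2}{1+\ell_t},\qquad
\kappa_t=K_0^\top\that_t=\frac{\hat b_t}{b_1},\\
L_t=\log(t+6),\qquad N_t=R_t+L_t^2.
\end{gather*}
Note that $P_t$ is $\Fc_{t-1}$-measurable. On $\Ec$ we have
$e_t=\ttil_t^\top\phi_t$, so $e_t^2=\alpha_t(1+\ell_t)$. The \emph{information
about the gain}, $J_t$, is the reciprocal of the diagonal entry of $P_t$ at
$u_t$. It is nondecreasing, $J_t\ge\lmin(V_t)$, and by Cauchy--Schwarz
\begin{equation}\label{eq:gain}
(1-\kappa_t)^2\le\frac{\rho_t}{b_1^2J_t}.
\end{equation}
The next lemma is classical \citep{LW82,Guo95}.

\begin{lemma}\label{lem:classical}
Almost surely, $\operatorname{tr}V_T\le C(T+N_T)$ and
\begin{gather}
\rho_T+(1+o(1))\sum_{t<T}\alpha_t
=(\sigma^2+o(1))\sum_{t<T}\frac{\ell_t}{1+\ell_t}+O(1),\label{eq:energy}\\
\rho_T+\sum_{t<T}\alpha_t+\sum_{t<T}\frac{\ell_t}{1+\ell_t}
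\le C(L_T+\log N_T).\label{eq:classical}
\end{gather}
\end{lemma}

\section{Three estimates}\label{sec:estimates}

\subsection{Confidence ellipsoids via stitching}

Our first result improves on \eqref{eq:classical} whenever $V_t$ stays close to
a deterministic sequence, however ill-conditioned that sequence may be.

\begin{theorem}[Stitched ellipsoid]\label{th:stitch}
Assume (A2). Let $y_{t+1}=\theta^\top\phi_t+w_{t+1}$ for arbitrary adapted
$\phi_t\in\mathbb R^d$, and let $I=G_0\preceq G_1\preceq\cdots$ be any
deterministic matrices. Put $k_t=1+\lfloor\log_2\det G_t\rfloor$, and let
$\vartheta_t$ be the smallest $\vartheta\ge3$ with
$\vartheta^{-1}G_t\preceq V_t\preceq\vartheta G_t$. There is a constant
$C_*=C_*(d,\sigma,\beta,m,\nu)$ such that, for every $\delta\in(0,1)$,
\[
\Prob\Big(\forall t:\ \rho_t\le2\rho_0+C_*\,\delta^{-2/\beta}\,k_t^\nu\,
(\log\vartheta_t)^3\log\frac{k_t\vartheta_t}{\delta}\Big)\ge1-\delta.
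\]
\end{theorem}

The factor $k_t^\nu$ pays for a union bound over epochs under heavy tails. What
matters below is that $\nu<1$. For the regulator, the distortion $\vartheta_t$
is controlled by the regret.

\begin{lemma}\label{lem:distort}
With $G_t$ as in \eqref{eq:G}, almost surely $\vartheta_t\le CN_t$.
Consequently,
\begin{gather}
\rho_t\le CL_t^\nu(\log N_t)^4,\label{eq:radius}\\
\ell^w_t:=\|\phi^w_t\|_{P_t}^2\le Ct^\nu\min\{1,N_t/t\}\le CN_t^\nu
\qquad(t\ge1).\label{eq:lw}
\end{gather}
\end{lemma}

\subsection{Large regret requires information}

A nearly vanishing gain estimate can cause an enormous input. Such an input is
also very informative about the gain. The following bound expresses this, and
its first part needs no lower bound on $|\hat b_t|$.

\begin{theorem}[Regret versus information]\label{th:apriori}
Let $\omega=(3d+2)/(1-\nu)$. Almost surely on $\Ec$,
\[
N_T\le C(J_T+L_T)^{2\omega}.
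\]
If in addition $\inf_t|\kappa_t|>0$, then $N_T\le CL_T^\omega$.
\end{theorem}

\subsection{The regulator excites itself}

The coefficient with which the regulator responds to the latest noise is itself
an estimate. It keeps fluctuating on the scale $t^{-1/2}$, and these
fluctuations act as a probing signal of energy $\sum_t1/t$. Only a large
estimated gain can damp them. Put
$\bar\kappa_T=\max\{|\kappa_{t-1}|:T^{1/4}\le t\le T^{1/2}\}$.

\begin{theorem}[Self-excitation]\label{th:excite}
Almost surely on $\Ec$, there are $c>0$ and $T_0$ such that every $T\ge T_0$
with $N_T\le T^{1/4}$ satisfies
\[
\lmin(V_T)\ge\frac{cL_T}{(1+\bar\kappa_T)^2}.
\]
\end{theorem}

\section{Convergence of the regulator}\label{sec:main}

\subsection{The main theorem}

\begin{theorem}\label{th:main}
Assume (A1)--(A3). Almost surely on $\Ec$, the regulator
\eqref{eq:rls}--\eqref{eq:control} has the following properties.
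\begin{enumerate}
\item[(a)] It is stable and optimal:
\[
\sum_{t<T}(y_t^2+u_t^2)=O(T),\qquad e_t\to0,\qquad
\frac1T\sum_{t=1}^T(y_t-y^*_t)^2\to\sigma^2.
\]
\item[(b)] It is strongly consistent: $\liminf_T\lmin(V_T)/\log T>0$, and
  $\|\that_T-\theta\|^2=O((\log T)^{-\gamma})$ for every $\gamma<1-2/\beta$.
\item[(c)] It obeys the logarithm law $R_T/\log\det G_T\to\sigma^2$.
\end{enumerate}
\end{theorem}

\begin{proof}
We first show that $J_T\ge cL_T$. Let $T$ be large and
$T_1=\lceil T^{1/4}\rceil-1$. Suppose that $J_T\le L_T$.
Theorem~\ref{th:apriori} gives $N_T\le CL_T^{2\omega}\le T^{1/4}$. Then
\eqref{eq:radius} gives $\max_{t\le T}\rho_t=o(L_T)$, and \eqref{eq:gain} gives
$(1+\bar\kappa_T)^2\le8+o(L_T)/J_{T_1}$. By Theorem~\ref{th:excite},
\[
J_T\ge\frac{cL_T}{8+o(L_T)/J_{T_1}}\ge\min\{c'L_T,\ 5J_{T_1}\}
\]
for some $c'\in(0,1]$ that does not depend on $T$. The bound
$J_T\ge\min\{c'L_T,5J_{T_1}\}$ is trivial when $J_T>L_T$. Since
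$5L_{T_1}\ge L_T$, we have $J_T/L_T\ge\min\{c',J_{T_1}/L_{T_1}\}$ for all large
$T$. Induction on $T$ gives $\inf_TJ_T/L_T>0$.

Theorem~\ref{th:apriori} and \eqref{eq:radius} now give
$\rho_t\le CJ_t^\nu\log^4(2+J_t)=o(J_t)$. Thus $\kappa_t\to1$ by
\eqref{eq:gain}, and $\inf_t|\kappa_t|>0$ on $\Ec$. The second part of
Theorem~\ref{th:apriori} yields $N_T\le CL_T^\omega$. So
Theorem~\ref{th:excite} applies to all large $T$, and
\begin{equation}\label{eq:final}
\lmin(V_T)\ge cL_T,\qquad \rho_T\le CL_T^\nu(1+\log L_T)^4.
\end{equation}
As $\|\ttil_T\|^2\le\rho_T/\lmin(V_T)$ and $\nu>2/\beta$ is arbitrary, (b)
follows.

Put $\bar\phi_t=\phi_t-K_0e_t$. From $e_t=\ttil_t^\top\phi_t$ and
$K_0^\top\ttil_t=1-\kappa_t$ we obtain
\begin{equation}\label{eq:ideal}
\kappa_te_t=\ttil_t^\top\bar\phi_t.
\end{equation}
By \eqref{eq:rep}, \eqref{eq:lw} and \eqref{eq:final},
\[
|\kappa_te_t|\le\sqrt{\rho_t\ell^w_t}+C\|\ttil_t\|\big(1+\max_{s<t}|e_s|\big)
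=o(1)\big(1+\max_{s<t}|e_s|\big).
\]
Hence $(e_t)$ is bounded, and then $e_t\to0$. The rest of (a) follows from
$\operatorname{tr}V_T\le C(T+N_T)$, the identity
$y_{t+1}-y^*_{t+1}=e_t+w_{t+1}$, and \eqref{eq:chow2}.

Finally, $\ell_t\le2\ell^w_t+C/\lmin(V_t)\to0$. Since
$\det V_{t+1}=(1+\ell_t)\det V_t$, Lemma~\ref{lem:distort} gives
\[
\sum_{t<T}\frac{\ell_t}{1+\ell_t}\sim\log\det V_T=\log\det G_T+O(\log L_T).
\]
Also $\log\det G_T\ge\log T-O(1)$ because $\Gamma\ne0$, while
$\rho_T=o(\log T)$. Thus \eqref{eq:energy} gives
$\sum_{t<T}\alpha_t\sim\sigma^2\log\det G_T$. Since
$e_t^2=\alpha_t(1+\ell_t)$ and $\ell_t\to0$, this proves (c).
\end{proof}

\subsection{Explicit logarithm laws}

\begin{corollary}\label{cor:law}
Under (A1)--(A3), the following hold almost surely on $\Ec$. If $y^*\equiv0$,
then $R_T\sim\sigma^2\operatorname{rank}(\Gamma)\log T$. If $A$ and $B$ have no
common zero and $(a_p,b_q)\ne(0,0)$, then \eqref{eq:example} holds for every
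bounded reference.
\end{corollary}

For regulation of a coprime plant the coefficient is $(p+q-1)\sigma^2$, as in
the known-gain law. So ignorance of the gain has no first-order cost there. For
a nonzero set point the coefficient is $(p+q)\sigma^2$, and
\eqref{eq:example} interpolates between the two cases.

\section{Implications for closed-loop identification}\label{sec:ident}

When $y^*\equiv0$, all nonzero multiples of $\theta$ prescribe the same control.
The ideal controller therefore cannot identify $\theta$, and the stochastic
gradient estimator converges only to a random multiple of it \citep{BKW85}. By
Theorem~\ref{th:main}(b), least squares does find the correct multiple.

The information bound in (b) has the right order in this case. Indeed
$\theta^\top V_T\theta=\theta^\top V_0\theta+R_T$, so
$\lmin(V_T)\asymp\log T\asymp\log\lambda_{\max}(V_T)$. The consistency condition
of \citet{LW82}, namely $\log\lambda_{\max}(V_T)=o(\lmin(V_T))$, thus fails. The
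regulator lies exactly at the boundary of that condition, which is why the
smaller stitched radius is needed.

\section{Summary and future work}

We have shown that the least-squares self-tuning regulator needs no protection
against small gain estimates, and we have determined its regret to first order.
Our results are almost sure statements; they do not bound the expected regret or
the size of early transients. They concern one input, one output, unit delay and
white noise. Coloured noise calls for extended least squares, whose regressors
contain estimated noise terms, and Theorem~\ref{th:stitch} does not control the
resulting bias. Several inputs would require a version of
Theorem~\ref{th:excite} for a gain matrix. We leave both questions open.

\appendix

\section{Proofs of main results}\label{app:main}

\subsection{Proof of Theorem~\ref{th:stitch}}

Constants in this proof are deterministic. Let
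$S_t=\sum_{s<t}\phi_sw_{s+1}$. By \eqref{eq:rls},
$V_t\ttil_t=V_0\ttil_0-S_t$, so $\rho_t\le2\rho_0+2\|S_t\|_{P_t}^2$.

\paragraph{One mixture.}
Fix a deterministic $\Lambda\succ0$ and $\delta'\in(0,1)$. Put
$\zeta_s=(w_{s+1}^2+2\sigma^2)/3$ and
$U_t=\sum_{s<t}\zeta_s\phi_s\phi_s^\top$. The inequality
$\exp(x-x^2/6)\le1+x+x^2/3$, valid for all real $x$ \citep{Del09}, shows that
$\exp(\lambda^\top S_t-\frac12\lambda^\top U_t\lambda)$ is a supermartingale for
each $\lambda$. Integrate it over $\lambda\sim N(0,\Lambda^{-1})$. By Ville's
maximal inequality, with probability at least $1-\delta'$,
\begin{equation}\label{eq:mix}
\|S_t\|^2_{(\Lambda+U_t)^{-1}}\le
\log\frac{\det(\Lambda+U_t)}{\det\Lambda}+2\log\frac1{\delta'}
\qquad\text{for all }t.
\end{equation}

To compare $U_t$ with the design, put
$D_t=\Lambda+\sum_{s<t}\phi_s\phi_s^\top$ and
$\tau_t=\log(\det D_t/\det\Lambda)$. The adapted numbers
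$n_s=\phi_s^\top D_{s+1}^{-1}\phi_s=1-\det D_s/\det D_{s+1}$ satisfy
$\sum_{s<t}n_s\le\tau_t$. The adapted weights
$c_s=n_s/(1+\sum_{r\le s}n_r)^2$ sum to at most one. For
$Y=\sum_sc_s\zeta_s$, Jensen's inequality gives
$\E Y^{\beta/2}\le\E\sum_sc_s\zeta_s^{\beta/2}\le C$. So
$Y\le C\delta'^{-2/\beta}$ with probability at least $1-\delta'$. Since
$\phi_s\phi_s^\top\preceq n_sD_t$ for $s<t$,
\[
\Lambda+U_t\preceq\chi_tD_t,\qquad \chi_t=1+Y(1+\tau_t)^2.
\]
With \eqref{eq:mix}, we find that with probability at least $1-2\delta'$, for
all $t$,
\begin{equation}\label{eq:one}
\|S_t\|_{D_t^{-1}}^2\le\chi_t\Big(\tau_t+d\log\chi_t+2\log\frac1{\delta'}\Big)
\le C\delta'^{-2/\beta}(1+\tau_t)^2\Big(1+\tau_t+\log\frac1{\delta'}\Big).
\end{equation}

\paragraph{Stitching.}
For each value $k$ taken by $(k_t)$, let $G^{(k)}$ be $G_t$ at the first time
with $k_t=k$. Whenever $k_t=k$, the eigenvalues of $(G^{(k)})^{-1}G_t$ are at
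least one and have product at most two. Hence
$G^{(k)}\preceq G_t\preceq2G^{(k)}$. For all such $k$ and all $j\ge1$, apply
\eqref{eq:one} with
\[
\Lambda=2^{-j}G^{(k)},\qquad \delta'=c\,\delta\,(kj)^{-\nu\beta/2}.
\]
Since $\nu\beta/2>1$, a small $c$ makes the total failure probability at most
$\delta$. At time $t$, use $k=k_t$ and $j=\lceil\log_2\vartheta_t\rceil$. Then
$\Lambda\preceq V_t\preceq2^{2j+1}\Lambda$, so $D_t\preceq2V_t$ and
$\tau_t\le Cj$. Therefore
\[
\|S_t\|_{P_t}^2\le2\|S_t\|_{D_t^{-1}}^2
\le C\delta^{-2/\beta}(kj)^\nu j^2\Big(j+\log\frac k\delta\Big),
\]
which implies the stated bound.\qed

\subsection{Proof of Theorem~\ref{th:apriori}}

Recall that $\bar\phi_t=\phi_t-K_0e_t$, and put
$\bar\ell_t=\|\bar\phi_t\|_{P_t}^2$ and
$M_T=\max_{t<T}e_t^2/(1+\bar\ell_t)$ for $T\ge1$. We first prove that
\begin{equation}\label{eq:MT}
N_T^{1-\nu}\le C(M_T+L_T+\log N_T)^{3d+2}.
\end{equation}

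\paragraph{Few steps are exceptional.}
This step is a variant of the usual determinant potential argument. Take
$\mu\ge2$ with $(\mu/2)^3\ge1+\mu^2\|P_0\|$. Call $t$ \emph{exceptional} if
\[
\ell_t>\mu(1+\ell^w_t)+\|\phi_t-\phi^w_t\|^2/\mu.
\]
The quantity $\Phi_t=\det(V_t+\mu^2I)/\det V_t=\det(I+\mu^2P_t)$ is
nonincreasing and lies in $[1,(\mu/2)^{3d}]$. At an exceptional step,
\[
\frac{\Phi_{t+1}}{\Phi_t}
=\frac{1+\phi_t^\top(V_t+\mu^2I)^{-1}\phi_t}{1+\ell_t}
\le\frac{1+2\ell^w_t+2\|\phi_t-\phi^w_t\|^2/\mu^2}{\ell_t}\le\frac2\mu.
\]
So there are at most $3d$ exceptional steps.

\paragraph{Growth of the regret.}
By \eqref{eq:rep}, there is $C_0\ge1$ with
\[
\|\phi_t-\phi^w_t\|^2\le C_0(1+R_{t+1}),\qquad
\|\bar\phi_t-\phi^w_t\|^2\le C_0(1+R_t).
\]
Set $\mu=C_1(M_T+L_T+\log N_T)$, with $C_1\ge1$ independent of $T$. By
\eqref{eq:classical}, we may take $C_1$ so large that the count above applies
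and $C_0\sum_{t<T}\alpha_t\le\mu/2$. Put
$\Omega=1+\max_{t<T}\ell^w_t$ and $Y_t=2\mu^2\Omega+C_0(1+R_t)$.

At a nonexceptional step $t<T$ we have $1+\ell_t\le Y_{t+1}/\mu$. Hence
\[
Y_{t+1}-Y_t=C_0\alpha_t(1+\ell_t)\le(C_0\alpha_t/\mu)\,Y_{t+1}.
\]
All these steps together multiply $Y$ by at most
$\prod_{t<T}(1-C_0\alpha_t/\mu)^{-1}\le2$. At an exceptional step,
$e_t^2\le M_T(1+\bar\ell_t)\le C\mu Y_t$. It follows that
$Y_T\le C\mu^{3d}Y_0\le C\mu^{3d+2}\Omega$. Since $N_T\le Y_T$, and
$\Omega\le CN_T^\nu$ by \eqref{eq:lw}, this proves \eqref{eq:MT}.

\paragraph{Two bounds on $M_T$.}
Delete the coordinate $u_t$ from $\phi_t$ and $V_t$ to obtain $\phi'_t$ and
$V'_t$. Then $\det V_t=J_t\det V'_t$, and taking ratios of successive
determinants gives
\[
1+\ell_t=\frac{J_{t+1}}{J_t}\big(1+\phi_t'^\top V_t'^{-1}\phi'_t\big)
\le\frac{J_T}{J_0}(1+\bar\ell_t),\qquad t<T.
\]
The inequality holds because $\phi'_t$ is also a subvector of $\bar\phi_t$:
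restrict the maximum in
$\bar\ell_t=\max_\lambda(2\lambda^\top\bar\phi_t-\lambda^\top V_t\lambda)$ to
vectors that vanish at $u_t$. So
$M_T\le CJ_T\max_{t<T}\alpha_t\le CJ_T(L_T+\log N_T)$. If
$\log N_T\le J_T+L_T$, then \eqref{eq:MT} gives
$N_T\le C(J_T+L_T)^{2\omega}$. Otherwise it gives
$N_T\le C(\log N_T)^{2\omega}$, so $N_T\le C$. This proves the first claim.

Identity \eqref{eq:ideal} holds throughout $\Ec$, and it gives
$\kappa_t^2e_t^2\le\rho_t\bar\ell_t$. If $\inf_t|\kappa_t|>0$, then
$M_T\le C(L_T+\log N_T)$ by \eqref{eq:classical}. The same two cases, with $L_T$
in place of $J_T+L_T$, give $N_T\le CL_T^\omega$.\qed

\subsection{Proof of Theorem~\ref{th:excite}}

All limits are taken along those $T$ with $N_T\le T^{1/4}$. For such $T$, the
right side of \eqref{eq:classical} is at most $CL_T$. Let $W$ be the set of
integers in $[T^{1/4},T^{1/2}]$. For a set $\Sc$ of times put
$\mm(\Sc)=\sum_{t\in\Sc\cap W}1/t$, so that $\mm(W)\sim L_T/4$.

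\begin{lemma}\label{lem:fresh}
There is a constant $c_0\in(0,1]$ with the following property. Suppose that
$\{t\in\Sc\}$, $F_t$ and $F'_t$ are $\Fc_{t-1}$-measurable for each $t$ and do
not depend on $T$. Then, almost surely,
\[
\mm\{t\in\Sc:|F_t+F'_tw_t|\ge c_0|F'_t|\}\ge c_0\mm(\Sc)-o(1).
\]
The same holds with $\Fc_t$ and $w_{t+1}$ in place of $\Fc_{t-1}$ and $w_t$.
\end{lemma}
\begin{proof}
For $\Fc_{t-1}$-measurable $v$, we have $\E_{t-1}(w_t-v)^2=\sigma^2+v^2$, and
$\E_{t-1}|w_t-v|^\beta$ is at most a deterministic multiple of
$(\sigma^2+v^2)^{\beta/2}$. The Paley--Zygmund inequality gives $c_0$ with
$\Prob(|w_t-v|\ge c_0\mid\Fc_{t-1})\ge c_0$. If $E_t$ is the event that $t$
belongs to the displayed set, then
$\sum_tt^{-1}(1_{E_t}-\Prob(E_t\mid\Fc_{t-1}))$ is an $L^2$-bounded martingale.
It converges, so its sum over $W$ tends to zero. The shifted version is
identical.
\end{proof}

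\paragraph{Step 1: the unpredictable part of $x_t$.}
Set $x_s=0$ for $s<0$ and $\xi_t=(x_{t-1},\dots,x_{t-d+1})^\top$. Let $\gamma_t$
minimize $\|\gamma\|^2+\sum_{s<t}(x_s-\gamma^\top\xi_s)^2$, and put
\[
\varepsilon_t=x_t-\gamma_t^\top\xi_t,\qquad
h_t=\xi_t^\top\Big(I+\sum_{s<t}\xi_s\xi_s^\top\Big)^{-1}\xi_t.
\]
This auxiliary regression is used only in the analysis. The standard recursion
for a residual sum of squares gives
\begin{equation}\label{eq:ridge}
\min_\gamma\Big\{\|\gamma\|^2+\sum_{t<n}(x_t-\gamma^\top\xi_t)^2\Big\}
=\sum_{t<n}\frac{\varepsilon_t^2}{1+h_t}.
\end{equation}
Steps 2--4 bound this quantity from below. By \eqref{eq:rep},
\begin{equation}\label{eq:innov}
\phi_t=f_t+H_0w_t+K_0\varepsilon_t,\qquad
\text{with $f_t$ measurable for $\Fc_{t-1}$.}
\end{equation}

\paragraph{Step 2: an occupation bound.}
Define
\[
v_t=\|H_0\|_{P_t}^2,\qquad Z_t=\frac{H_0^\top\that_t}{\sqrt{v_t}},\qquad
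g_t=\frac{H_0^\top P_t\phi_t}{\sqrt{v_t}},\qquad s_t=\frac{g_t}{1+\ell_t}.
\]
Since $H_0^\top\theta=0$, we have $Z_t^2\le\rho_t$. Also $g_t^2\le\ell_t$. For
$t\in W$ we have $\operatorname{tr}V_t\le C(t+N_T)\le Ct$, so
\begin{equation}\label{eq:v}
v_{t-1}\ge v_t\ge c/t.
\end{equation}
The recursion \eqref{eq:rls} gives, on $\Ec$,
\begin{equation}\label{eq:Z}
Z_{t+1}=\sqrt{v_t/v_{t+1}}\,\big(Z_t+s_t(e_t+w_{t+1})\big),\qquad
1\le v_t/v_{t+1}\le1+\ell_t.
\end{equation}

We use a discrete form of the convexity argument for occupation times of
diffusions \citep[cf.][]{Kry80}. Fix $\eta\in\{1,\frac12,\frac13,\dots\}$. Let
$\psi(x)=x^2$ for $|x|\le2\eta$ and $\psi(x)=4\eta|x|-4\eta^2$ otherwise. This
function is even, convex and $4\eta$-Lipschitz, and
\[
\psi(x+x')\ge\psi(x)+\psi'(x)x'+1_{\{|x|\le\eta\}}\min\{x'^2,\eta^2\}.
\]
Hence \eqref{eq:Z} implies
\[
\psi(Z_{t+1})\ge\psi(Z_t)+\psi'(Z_t)s_tw_{t+1}
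+1_{\{|Z_t|\le\eta\}}\min\{s_t^2w_{t+1}^2,\eta^2\}-4\eta|s_te_t|.
\]
Sum over $t<T$. We have $\psi(Z_T)\le4\eta\sqrt{\rho_T}=o(L_T)$. Since
$\sum_{t<T}s_t^2\le CL_T$, the martingale term is $o(L_T)$ by \eqref{eq:chow1}.
By Cauchy--Schwarz,
\[
\sum_{t<T}|s_te_t|\le
\Big(\sum_{t<T}\frac{\ell_t}{1+\ell_t}\sum_{t<T}\alpha_t\Big)^{1/2}\le CL_T.
\]
Thus, with $C$ independent of $\eta$,
\begin{equation}\label{eq:occ}
\sum_{t<T}1_{\{|Z_t|\le\eta\}}\min\{s_t^2w_{t+1}^2,\eta^2\}\le C\eta L_T+o(L_T).
\end{equation}

\paragraph{Step 3: regular times.}
Call $t\in W$ \emph{regular} if
\[
\ell_{t-1},\ell_t\le t^{-3/4},\qquad h_t\le1,\qquad(e_{t-1}+w_t)^2\le t^{1/4}.
\]
The sums of $\min\{\ell_t,1\}$ and $\min\{h_t,1\}$ over $t<T$ are at most twice
the corresponding log-determinant ratios, hence at most $CL_T$. So the times
violating a condition on $\ell$ or $h$ have $\mm$-weight at most
$CT^{-1/16}L_T$. Those violating the last condition have weight at most
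$2T^{-5/16}R_T+2\sum_{t\in W}t^{-5/4}w_t^2=o(1)$. The irregular times therefore
have weight $o(1)$.

Put $r_t=(\that_t-\that_{t-1})^\top\phi_t
=\phi_t^\top P_t\phi_{t-1}(e_{t-1}+w_t)$. At a regular time, for large $T$,
\begin{equation}\label{eq:reg}
|r_t|\le t^{-5/8},\qquad |s_t|\ge|g_t|/2,\qquad
|Z_{t-1}|\le\eta/2\ \Longrightarrow\ |Z_t|\le\eta.
\end{equation}
The first bound uses
$|\phi_t^\top P_t\phi_{t-1}|\le\sqrt{\ell_t\ell_{t-1}}$. The last follows from
\eqref{eq:Z} and $|s_{t-1}(e_{t-1}+w_t)|\le t^{-1/4}$.

\paragraph{Step 4: $\varepsilon_t$ is often of order $t^{-1/2}$.}
Substituting \eqref{eq:innov} into \eqref{eq:control} and into the definition of
$g_t$ gives
\begin{align}
\kappa_{t-1}\varepsilon_t+r_t
&=(y^*_{t+1}-\that_{t-1}^\top f_t)-\sqrt{v_{t-1}}\,Z_{t-1}\,w_t,\label{eq:I}\\
g_t-\frac{H_0^\top P_tK_0}{\sqrt{v_t}}\,\varepsilon_t
&=\frac{H_0^\top P_tf_t}{\sqrt{v_t}}+\sqrt{v_t}\,w_t.\label{eq:II}
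\end{align}
Both right sides have the form required by Lemma~\ref{lem:fresh}. The
coefficient of $\varepsilon_t$ in \eqref{eq:II} is at most $\|K_0\|_{P_0}$ in
absolute value. Put
\[
\Sc=\{t:|Z_{t-1}|\le\eta/2\},\qquad
\Dc=\big\{t\text{ regular}:(1+|\kappa_{t-1}|)\,|\varepsilon_t|
\ge\eta^2/\sqrt t\big\}.
\]
In what follows $\eta$ is small, and $T$ is large depending on $\eta$. Since
$\eta$ ranges over a countable set, it may be chosen to depend on the sample
path.

Apply Lemma~\ref{lem:fresh} to \eqref{eq:I} on the complement of $\Sc$. By
\eqref{eq:v}, times of total weight at least $c_0\mm(\Sc^c)-o(1)$ satisfy
$|\kappa_{t-1}\varepsilon_t+r_t|\ge c\eta/\sqrt t$. By \eqref{eq:reg}, the
regular ones among them lie in $\Dc$. Thus
\begin{equation}\label{eq:D1}
c_0\mm(\Sc^c)\le\mm(\Dc)+o(1).
\end{equation}

Next apply Lemma~\ref{lem:fresh} to \eqref{eq:II} on $\Sc$, and then its shifted
version to $w_{t+1}$ on the resulting set. This gives times in $\Sc$, of total
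weight at least $c_0^2\mm(\Sc)-o(1)$, at which $|w_{t+1}|\ge c_0$ and
\eqref{eq:II} has absolute value at least $c/\sqrt t$. If such a time is regular
and outside $\Dc$, then $|g_t|\ge c/(2\sqrt t)$. By \eqref{eq:reg} it then
contributes at least $c'/t$ to \eqref{eq:occ}, with $c'$ independent of $\eta$.
Hence
\begin{equation}\label{eq:D2}
c_0^2\mm(\Sc)\le\mm(\Dc)+C\eta L_T+o(L_T).
\end{equation}
Add \eqref{eq:D1} and \eqref{eq:D2}, and fix $\eta$ small enough. We obtain
$\mm(\Dc)\ge cL_T$. Since $h_t\le1$ on $\Dc$, \eqref{eq:ridge} now gives
\begin{equation}\label{eq:AR}
\|\gamma\|^2+\sum_{t<n}(x_t-\gamma^\top\xi_t)^2
\ge\frac{cL_T}{(1+\bar\kappa_T)^2}
\qquad\text{for all }\gamma\text{ and all }n>\sqrt T.
\end{equation}

\paragraph{Step 5: from $x_t$ to the regressor.}
We multiply through by $B$, as is usual when transferring excitation
\citep{CG91}, and then use spectral factorization. Let $\lambda$ be a unit
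vector. We may assume that $\lambda^\top V_T\lambda\le L_T$. Write
$\lambda^\top\phi_t=\lambda_y(z)y_t+\lambda_u(z)u_t$, with polynomials of degrees
less than $p$ and $q$ respectively. For $t\ge d$, the plant equations give
\begin{equation}\label{eq:filter}
B(z)\lambda^\top\phi_t=F(z)x_t+Q(z)w_t,\qquad
Q=\lambda_yB-\lambda_uA,\qquad F=\lambda_u+zQ.
\end{equation}
Both $F$ and $Q$ have degree less than $d$, and we measure them by the Euclidean
norm of their coefficients. Since $Q(z)=B(z)\sum_j\lambda^\top H_jz^j$,
Lemma~\ref{lem:distort} gives
\[
\|Q\|^2\le C\lambda^\top\Gamma\lambda
\le CN_T\,\lambda^\top V_T\lambda/T\le CT^{-3/4}L_T.
\]
The linear map $\lambda\mapsto(F,Q)$ is injective. So $c\le\|F\|\le C$ for large
$T$, uniformly in $\lambda$.

At most $T^{1/4}$ times $t<T$ have $|e_t|>1$. We can therefore choose
$n\in(\sqrt T,2\sqrt T]$ with $|e_t|\le1$ for $n-d\le t<n$. Let $x^{(n)}$ equal
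$x$ on $[0,n)$ and vanish elsewhere. In the following sum, the terms with $t<d$
or $t\ge n$ contribute $O(1)$, and \eqref{eq:filter} controls the others:
\begin{equation}\label{eq:Fx}
\sum_{t\in\mathbb Z}\big(F(z)x^{(n)}_t\big)^2
\le C\big(1+\lambda^\top V_T\lambda+n\|Q\|^2\big)\le C\lambda^\top V_T\lambda.
\end{equation}
The last step uses $\lambda^\top V_T\lambda\ge\lmin(V_0)$.

For each zero $z_i$ of $F$ in the open unit disc, replace the factor $z-z_i$ by
$1-\bar z_iz$. The resulting real polynomial $\tilde F$ has the same modulus as
$F$ on the unit circle. By Parseval's identity, $\|\tilde F\|=\|F\|$ and
\eqref{eq:Fx} also holds for $\tilde F$. Moreover
$\tilde F(z)=\tilde F(0)\prod_i(1-\varsigma_iz)$, with fewer than $d$ factors and
$|\varsigma_i|\le1$. Hence $|\tilde F(0)|\ge2^{-d}\|F\|\ge c$, and for $t<n$,
\[
\tilde F(z)x^{(n)}_t=\tilde F(0)\,(x_t-\gamma^\top\xi_t)
\qquad\text{with }\|\gamma\|\le2^d.
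\]
For this $\gamma$, the left side of \eqref{eq:AR} is at most
$C\lambda^\top V_T\lambda$. This proves the theorem.\qed

\section{Additional proofs}\label{app:other}

\subsection{Proof of Lemma~\ref{lem:classical}}

By \eqref{eq:rep}, Young's convolution inequality and \eqref{eq:chow2}, we have
$\sum_{t<T}\|\phi_t\|^2\le C(T+R_T)$, which bounds the trace. The recursion
\eqref{eq:rls} gives
\[
\rho_{t+1}-\rho_t=w_{t+1}^2-\frac{(\ttil_t^\top\phi_t+w_{t+1})^2}{1+\ell_t}
=\frac{\ell_t}{1+\ell_t}w_{t+1}^2-\alpha_t
-\frac{2\,\ttil_t^\top\phi_t}{1+\ell_t}w_{t+1}.
\]
Summing and applying \eqref{eq:chow1} and \eqref{eq:chow2} proves
\eqref{eq:energy}. Then \eqref{eq:classical} follows from the trace bound and
$\sum_{t<T}\ell_t/(1+\ell_t)\le\log(\det V_T/\det V_0)$.\qed

\subsection{Proof of Lemma~\ref{lem:distort}}

Let $\Delta_t=\sum_{j\le t}K_je_{t-j}$, so that
$\sum_{s<t}\|\Delta_s\|^2\le CR_t$. Each $\phi^w_s$ lies in the range of
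$\Gamma$, and $\sum_{s<t}\|\phi^w_s\|^2\le Ct$. Hence
$\sum_{s<t}\phi^w_s\phi_s^{w\top}\preceq Ct\Gamma$, and \eqref{eq:rep} gives
$V_t\preceq CN_tG_t$.

For the reverse bound, let $\Pi$ be the orthogonal projection onto the range of
$\Gamma$, and choose $j_0$ so that $H_0,\dots,H_{j_0}$ span that range. Set
$w_s=0$ for $s\le0$, and fix $j\le j_0$. By \eqref{eq:chow1} and
\eqref{eq:chow2}, $t^{-1}\sum_{s<t}w_{s-i}w_{s-j}\to\sigma^21_{\{i=j\}}$. These
averages are bounded uniformly in $i$, so dominated convergence gives
\[
\sum_{s<t}\phi^w_sw_{s-j}=t\,(\sigma^2H_j+o(1)),
\]
where the error lies in the range of $\Gamma$. Martingale convergence and
Kronecker's lemma give $\|\sum_{s<t}\phi^*_sw_{s-j}\|\le C\sqrt t\,L_t$. By
Cauchy--Schwarz, $\|\sum_{s<t}\Delta_sw_{s-j}\|\le C\sqrt{tR_t}$ and
$|\sum_{s<t}\lambda^\top\phi_sw_{s-j}|\le C\sqrt t\,\|\lambda\|_{V_t}$. Thus,
uniformly in $\lambda$,
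\[
t\sigma^2|\lambda^\top H_j|\le o(t)\|\Pi\lambda\|
+C\sqrt t\,\big(\|\lambda\|_{V_t}+\sqrt{N_t}\,\|\lambda\|\big).
\]
Sum over $j\le j_0$ and use
$\sum_{j\le j_0}|\lambda^\top H_j|\ge c\|\Pi\lambda\|$ and $V_t\succeq cI$. This
gives $t\Gamma\preceq CN_tV_t$ for large $t$, and hence for all $t$. Since
$\phi^*_s=\phi_s-\phi^w_s-\Delta_s$, we also get
\[
\sum_{s<t}\phi^*_s\phi_s^{*\top}\preceq3V_t+Ct\Gamma+CR_tI\preceq CN_tV_t.
\]
Therefore $\vartheta_t\le CN_t$.

Since $k_t\le CL_t$, Theorem~\ref{th:stitch} with $\delta\downarrow0$ gives
\eqref{eq:radius}. For \eqref{eq:lw}, use $\|\phi^w_t\|^2\le Ct^\nu$, the fact
that $\phi^w_t$ lies in the range of $\Gamma$, and the two bounds
$P_t\preceq P_0$ and $P_t\preceq CN_t(I+t\Gamma)^{-1}$.\qed

\subsection{Proof of Corollary~\ref{cor:law}}

If $y^*\equiv0$, then $\phi^*_t=\iota_t$ is square summable. So
$\log\det G_T=\operatorname{rank}(\Gamma)\log T+O(1)$, and
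Theorem~\ref{th:main}(c) gives the first claim.

In the notation of \eqref{eq:filter}, $\Gamma\lambda=0$ exactly when
$\lambda_yB=\lambda_uA$. Under the coprimeness and order conditions, this forces
$(\lambda_y,\lambda_u)$ to be a constant multiple of $(A,B)$. The kernel of
$\Gamma$ is therefore spanned by $\theta$. The compression of $G_T$ to the range
of $\Gamma$ has $d-1$ eigenvalues of order $T$. Since
$\theta^\top\phi^*_t=y^*_{t+1}$, its Schur complement is a constant multiple of
\[
\min_{v\perp\theta}\Big\{\|\theta\|^2+\|v\|^2+Tv^\top\Gamma v
+\sum_{t<T}(y^*_{t+1}+v^\top\phi^*_t)^2\Big\}
\asymp1+\sum_{t=1}^Ty_t^{*2}.
\]
The upper bound follows by taking $v=0$. The lower bound follows from
$\sum_{t<T}(v^\top\phi^*_t)^2\le CTv^\top\Gamma v$ for $v\perp\theta$. Hence
$\log\det G_T=(d-1)\log T+\log(1+\sum_{t\le T}y_t^{*2})+O(1)$, and
Theorem~\ref{th:main} gives \eqref{eq:example}.\qed

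\end{document}
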